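\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{result}{Result}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Descend}{\textsf{Descend}}
\newcommand{\Search}{\textsf{Search}}
\newcommand{\Support}{\textsf{Support}}
\newcommand{\List}{\textsf{List}}
\newcommand{\Explore}{\textsf{Explore}}
\newcommand{\Chk}{\textsf{Check}}
\DeclareMathOperator{\conv}{Conv}
\DeclareMathOperator{\vol}{vol}

\title{Convex Extension and Polylogarithmic Convexity Testing\\ in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{convexity testing}, we have oracle access to a real-valued function on the grid $[n]^d$. We must decide whether it extends to a convex function on $\R^d$, or has to be changed at an $\epsilon$ fraction of the points before it does. Parnas, Ron and Rubinfeld (2003) gave a logarithmic tester for $d=1$ and asked about higher dimensions. Belovs, Blais and Bommireddi (2020) showed that nonadaptive testers need polynomially many queries once $d\ge2$. They asked whether an adaptive tester can do with polylogarithmically many, even for $d=2$. We show that it can, in every fixed dimension.
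\begin{itemize}
\item We give a tester with one-sided error that makes $O(\epsilon^{-1}\log^d n)$ queries. Previously, a polylogarithmic tester was known for the line and for the stripe $[3]\times[n]$.
\item The tester works on the lattice points of any convex body, and needs no assumption on the range of the function.
\item The proof shows that the points passing a local check form a partial function with a convex extension. Its main step is that a point can list, with logarithmically many queries, the approximate shapes of the sublevel sets around it for all linear tilts of the function at once.
\end{itemize}
\end{abstract}

\section{Introduction}

A real-valued function on a finite set of points in $\R^d$ is \emph{convex} if it is the restriction of a convex function on all of $\R^d$. In \emph{convexity testing}, the function is available only through an oracle, and we want to tell from a few of its values whether it is convex or far from convex. We study this problem on the grid $[n]^d$ when the dimension $d$ is fixed.

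Earlier work falls into three groups. The first concerns the line. Parnas, Ron and Rubinfeld~\cite{PRR} gave a tester with $O(\epsilon^{-1}\log n)$ queries and raised the question of higher dimensions. The complexity on the line is now known to be $\Theta(\epsilon^{-1}\log(\epsilon n))$~\cite{BenEliezer,BBB}.

The second group treats related problems in higher dimensions, such as convexity along axis-parallel lines~\cite{BlaisRY}, bounded functions under the $L_1$ distance~\cite{BermanRY}, and convexity of sets~\cite{RV}. These results do not give a tester for our problem, where a violation may be arbitrarily small and may lie in any direction.

The third, and the closest to this paper, is the work of Belovs, Blais and Bommireddi~\cite{BBB}. For constant $\epsilon$ and $d\ge2$, they proved that a nonadaptive tester on $[n]^d$ needs $\Omega((n/d)^{d/2})$ queries. They also gave an adaptive tester for the stripe $[3]\times[n]$ with $O(\log^2 n)$ queries. They left open whether polylogarithmically many queries suffice on $[n]^2$, and more generally on $[n]^d$ for fixed $d$. To our knowledge, no tester with $n^{o(1)}$ queries was known for any $d\ge2$.

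We approach the question through \emph{partial function extension}, following Bhaskar and Kumar~\cite{BK}. To test subadditive and XOS functions, they characterize the extendible partial functions, call a point bad if a check around it fails, and show that the points that are not bad form an extendible partial function. A function that is far from the property must then have many bad points. (For sortedness, an argument of this type goes back to Erg\"un et al.~\cite{EKKRV}.) They also study convex extension through supporting hyperplanes, but they do not consider testing convexity. We combine these two parts of their work. What has to be supplied is a check that is cheap, and yet forces two points that pass it to be consistent with each other.

Formally, a \emph{partial function} is a map $f:D\to\R$ on a finite set $D\subseteq\R^d$. It is \emph{extendible} if some convex function on $\R^d$ agrees with it on $D$. A finite set $X\subseteq\Z^d$ is \emph{lattice-convex} if $\conv(X)\cap\Z^d=X$; the grid $[n]^d$ is an example. A function on $X$ is convex if it is extendible, and is \emph{$\epsilon$-far} from convex if it differs from every convex function on at least $\epsilon|X|$ points. A \emph{tester with one-sided error} always accepts a convex function, and rejects an $\epsilon$-far function with probability at least $2/3$. We count only queries, and make no claim about running time.

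Throughout, $X$ is a nonempty lattice-convex set, $N:=|X|$ and $L:=\log_2(2N)$. The constants in $O(\cdot)$ depend only on $d$. A vector $s\in\R^d$ is a \emph{supporting slope} of $f:D\to\R$ at $x\in D$ if $f(y)\ge f(x)+\ip{s}{y-x}$ for all $y\in D$. The proofs of two elementary lemmas are in the appendix.

\paragraph*{Our Contribution.}
Our main result answers the question of Belovs, Blais and Bommireddi.

\begin{result}
For every fixed $d$, convexity on a lattice-convex set of $N$ points in $\Z^d$ has an adaptive tester with one-sided error that makes $O(\epsilon^{-1}\log^d N)$ queries. On $[n]^d$ this is $O(\epsilon^{-1}\log^d n)$.
\end{result}

With the nonadaptive lower bound of~\cite{BBB}, this shows that adaptivity gives an exponential saving in every fixed dimension $d\ge2$.

The check at a point has two parts. In the first, the point $x$ looks for a supporting slope $s$, and confirms it by searching for the minimum of $f-\ip{s}{\cdot}$.

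\begin{result}
A supporting slope of a convex function on $X$ at a given point can be found deterministically with $O(\log^d N)$ queries, whatever the magnitudes of the function values.
\end{result}

The search samples a shrinking sequence of ellipsoids, and discards most of the domain unseen. If $f$ is not convex, it may discard a point $y$ that lies below the plane through $x$. The second part of the check guards against this. The point $y$ compares its own value with every sample that a search could use to discard it. It must do so for all slopes at once, since it does not know $x$. For some points, such as the apex of a cone, this involves very many ellipsoids. The following result, stated precisely as Lemma~\ref{lem:list}, shows that the number is small on average.

\begin{result}
Let $f$ be convex and $z\in X$. With $O(\log N)$ queries we can list $O(\log N)$ ellipsoids with the following property. For every affine function $\ell$, if the set $\{f\le\ell\}$ is thick in the lattice and $z$ lies well inside it, then it is approximated by an ellipsoid on the list.
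\end{result}

The reason is that every such set has roughly the shape of a sublevel set of the single function $v\mapsto f(z+v)+f(z-v)$. These sublevel sets are nested, and they do not depend on $\ell$.

\section{Minimization and Supporting Slopes}

In this section $f:X\to\R$ is convex, and we show how to find a supporting slope. The ingredients are classical. Our search for a minimum follows Lenstra's algorithm for integer programming~\cite{Lenstra}: it shrinks an ellipsoid until the ellipsoid is flat, and then recurses on lattice hyperplanes. Versions of that algorithm for comparison oracles are known~\cite{Chirkov}. We give our own, because the tester needs each ellipsoid to approximate a sublevel set from inside as well as from outside, and needs the ellipsoids to come from a fixed discrete family. We pass from minimization to supporting slopes by parametric search~\cite{Megiddo,Matousek}.

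We begin with the standard characterization of extendibility, which is the dual form of the one used in~\cite{BK}.

\begin{lemma}\label{lem:ext}
A partial function $f:D\to\R$ is extendible iff it has a supporting slope at every point of $D$.
\end{lemma}
\begin{proof}
A convex function on $\R^d$ has a subgradient at every point. Conversely, if $D\neq\emptyset$ and $s_x$ is a supporting slope at each $x\in D$, then $u\mapsto\max_{x\in D}\{f(x)+\ip{s_x}{u-x}\}$ is a convex extension.
\end{proof}

\paragraph*{Convex orders.}
A total order $\prec$ on a lattice-convex set $Y$ is \emph{convex} if no point lies in the convex hull of the points that precede it. For $p\in Y$, the set $\{y\in Y:y\preceq p\}$ is an \emph{initial segment}, and we write $S(p)$ for its convex hull. For a convex order,
\begin{equation}\label{eq:seg}
\text{every lattice point of $S(p)$ lies in $Y$ and is $\preceq p$.}
\end{equation}
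When we order points by the values of a function, we always break ties lexicographically. For $s\in\R^d$, let $\prec_s$ be the order on $X$ given by $f(y)-\ip{s}{y}$.

\begin{lemma}\label{lem:order}
\begin{enumerate}[(i)]
\item If $b$ is convex on a lattice-convex set $Y$, and $a$ is affine and positive on $Y$, then the order given by $b/a$ is convex. In particular, $\prec_s$ is convex.
\item Every initial segment of $\prec_s$ equals $\{y\in X:f(y)\le\ell(y)\}$ for some affine function $\ell$.
\end{enumerate}
\end{lemma}

\paragraph*{Ellipsoids.}
Let $1\le k\le d$. All ellipsoids in $\R^k$ are closed and full-dimensional. An ellipsoid $A$ has a centre $c_A$, and $\|\cdot\|_A$ is the norm with unit ball $A-c_A$. An \emph{$A$-ball} is a closed ball in this norm, and $tA$ is the $A$-ball of radius $t$ around $c_A$. For $t\ge1$, ellipsoids $A$ and $B$ are \emph{$t$-close} if $A\subseteq tB$ and $B\subseteq tA$. We call $A$ \emph{$\delta$-thick} if every $A$-ball of radius $\delta$ contains a point of $\Z^k$. We fix the constants
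\[
\kappa:=9d,\qquad \delta_0:=\frac{1}{15\kappa^d},\qquad \delta_1:=\frac{\delta_0}{4\kappa}.
\]
The next lemma collects the geometric facts that we need.

\begin{lemma}\label{lem:ell}
Let $1\le k\le d$ and $\delta\in\{\delta_0,\delta_1\}$.
\begin{enumerate}[(E1)]
\item If $A\subseteq tB$, then $\|\cdot\|_B\le t\|\cdot\|_A$, and $rA\subseteq rtB$ for all $r\ge1$. Hence if $A,B$ are $t$-close and $B,C$ are $t'$-close, then $A,C$ are $tt'$-close.
\item There is a family of ellipsoids in $\R^k$, called \emph{standard}, with two properties. For every convex body $P$ there is a standard $A$ with $A\subseteq P\subseteq4dA$. For every $t$, each ellipsoid is $t$-close to a number of standard ellipsoids that is bounded in terms of $d$ and $t$.
\item Let $D$ be an $A$-ball of radius $r'>2r$. If every $A$-ball of radius $r$ inside $D$ meets the finite set $R$, then $\conv(R\cap D)$ contains the $A$-ball of radius $r'-2r$ concentric with $D$.
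\item If $A$ is $\delta$-thick, then $1\le\vol A\le4^k|\frac12A\cap\Z^k|$, and $|tA\cap\Z^k|\le(t+1)^k\vol A$ for all $t>0$. Further, there is a set $R_A\subseteq\kappa A\cap\Z^k$ of size $O(1)$ that meets every $A$-ball of radius $2\delta$ inside $\kappa A$.
\item If $A$ is not $\delta$-thick, then $\kappa A\cap\Z^k$ is covered by $O(1)$ parallel hyperplanes.
\end{enumerate}
\end{lemma}

We make all the choices in this lemma once and for all, independently of $f$. The standard ellipsoid chosen for $P$ in (E2) is the \emph{rounding} of $P$. We call $R_A$ the \emph{net} of $A$; the value of $\delta$ will be clear from the context.

For each lattice-convex $Y\subseteq X$ of dimension $k\ge1$, we also fix affine coordinates that identify the lattice points in the affine hull of $Y$ with $\Z^k$. When we work in $Y$, ellipsoids and volumes refer to these coordinates. Convexity of functions and of orders does not depend on the coordinates.

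\paragraph*{The descent.}
Let $Y\subseteq\Z^k$ be lattice-convex of dimension $k\ge1$ with $|Y|\le N$. Let $\prec$ be a convex order on $Y$, and let $\delta\in\{\delta_0,\delta_1\}$. The procedure $\Descend(Y,\prec,\delta)$ starts with the rounding $A_0$ of $\conv(Y)$. As long as the current ellipsoid $A_i$ is $\delta$-thick, it does the following.
\begin{itemize}
\item Query the points of $R_{A_i}\cap Y$ and sort them as $r_1\prec r_2\prec\cdots$.
\item Find the least $j$ such that $P_j:=\conv\{r_1,\dots,r_j\}$ contains an $A_i$-ball of radius $\rho:=16d\delta$.
\item Let $A_{i+1}$ be the rounding of $P_j$, and let the \emph{pivot} $p_{i+1}$ be $r_j$.
\end{itemize}
It stops at the first ellipsoid $A_m$ that is not $\delta$-thick. For the analysis, let $p_0$ be the last point of $Y$ in the order, so that $S(p_0)=\conv(Y)$.

\begin{lemma}\label{lem:descend}
The procedure is well defined and stops with $m=O(L)$. For every $i\le m$,
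\begin{equation}\label{eq:sandwich}
A_i\subseteq S(p_i)\subseteq\kappa A_i ,
\end{equation}
and for every $i<m$, the ellipsoids $A_i$ and $A_{i+1}$ are $(\kappa/\delta)$-close.
\end{lemma}
\begin{proof}
For $i=0$, \eqref{eq:sandwich} holds by (E2). Suppose that it holds for $A:=A_i$ and $p:=p_i$, and that $A$ is $\delta$-thick.

By \eqref{eq:seg}, the points of $R_A\cap A$ lie in $Y$ and are $\preceq p$. By (E3), their convex hull contains an $A$-ball of radius $1-4\delta\ge\rho$. So $j$ exists, and $p':=r_j\preceq p$. Let $A'$ be the rounding of $P_j$. Then
\[
A'\subseteq P_j\subseteq S(p')\subseteq S(p)\subseteq\kappa A .
\]
The ellipsoid $4dA'$ contains $P_j$, and hence an $A$-ball of radius $\rho$. By (E1),
\begin{equation}\label{eq:norm}
\|\cdot\|_{A'}\le\frac{4d}{\rho}\,\|\cdot\|_A=\frac{1}{4\delta}\,\|\cdot\|_A .
\end{equation}
For $u\in A$ we have $\|u-c_{A'}\|_A\le1+\kappa$, and so $\|u-c_{A'}\|_{A'}\le\kappa/\delta$. Thus $A$ and $A'$ are $(\kappa/\delta)$-close.

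Next we show that $S(p')\subseteq\kappa A'$. Suppose that some $u\in S(p')$ has $\|u-c_{A'}\|_{A'}>9d$. The midpoints between $u$ and the points of $A'$ form an $A'$-ball of radius $1/2$, which lies in $S(p')\subseteq\kappa A$. By \eqref{eq:norm} this ball contains an $A$-ball of radius $2\delta$, and hence a point $r\in R_A$. By \eqref{eq:seg}, $r\in Y$ and $r\preceq p'$. Therefore $r\in P_j\subseteq4dA'$. But $\|r-c_{A'}\|_{A'}>9d/2-1/2\ge4d$, a contradiction. This proves \eqref{eq:sandwich} for $i+1$.

It remains to bound $m$. We claim that $P_j$ contains no $A$-ball of radius $4\rho$. Such a ball would contain two disjoint $A$-balls of radius $\rho+4\delta\le5\rho/4$, and one of them, say $D$, would avoid $r_j$. By \eqref{eq:seg}, every point of $R_A\cap D$ would be among $r_1,\dots,r_{j-1}$. By (E3), $P_{j-1}$ would then contain an $A$-ball of radius $\rho$, contrary to the choice of $j$.

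Take coordinates in which $A$ is the unit ball. By the claim, one semi-axis of $A'$ is shorter than $4\rho$. The others are at most $\kappa$. Hence
\[
\frac{\vol A'}{\vol A}\le4\rho\kappa^{k-1}\le64d\,\delta_0\,\kappa^{d-1}=\frac{64}{135}<\frac12 .
\]
If $A_0$ is $\delta$-thick, then $\vol A_0\le4^k|Y|$ by (E4), since $A_0\subseteq\conv(Y)$. Every $\delta$-thick ellipsoid has volume at least $1$. So $m=O(L)$.
\end{proof}

\paragraph*{Finding the minimum.}
From now on, \emph{thick} means $\delta_1$-thick. Let $Y\subseteq X$ be lattice-convex of dimension $k\ge1$, and let $A$ be a standard ellipsoid in $Y$ that is not thick. The hyperplanes in (E5) partition $Y\cap\kappa A$ into $O(1)$ nonempty sets, which we call the \emph{slices} of $A$. Each slice is lattice-convex and has dimension less than $k$.

The procedure $\Search(Y,\prec)$ works as follows. If $Y$ is a single point, it queries that point. Otherwise it runs $\Descend(Y,\prec,\delta_1)$, and calls $\Search(Y',\prec)$ for every slice $Y'$ of the last ellipsoid. It returns the least point that it has queried.

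\begin{lemma}\label{lem:search}
For a convex order $\prec$, $\Search(Y,\prec)$ returns the least point of $Y$. It queries $O(L)$ points, and it uses the order only through $O(L)$ comparisons between queried points.
\end{lemma}
\begin{proof}
The least point lies in $S(p_m)\subseteq\kappa A_m$, and hence in a slice. By induction on the dimension, it is queried. The recursion has depth at most $d$ and branching $O(1)$, and each descent sorts $O(L)$ sets of size $O(1)$.
\end{proof}

\paragraph*{Finding a supporting slope.}
We can now prove the second result.

\begin{theorem}\label{thm:support}
If $f:X\to\R$ is convex and $x\in X$, then a supporting slope of $f$ at $x$ can be found deterministically with $O(L^d)$ queries.
\end{theorem}
\begin{proof}
We first query $x$. Let $Q$ denote the set of points queried so far, and let $\Pi(Q)$ be the convex set of supporting slopes of $f|_Q$ at $x$. This set can only shrink as $Q$ grows. We prove the following by induction on $j\ge1$.
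\begin{quote}
Given an affine subspace $V\subseteq\R^d$ of dimension $j$, with $O(L^j)$ queries we can either find a point of $\Pi(X)\cap V$, or reach a set $Q$ with $\Pi(Q)\cap V=\emptyset$.
\end{quote}
The theorem is the case $V=\R^d$, where Lemma~\ref{lem:ext} rules out the second outcome.

Let $j=1$ and $V=\{s_0+\tau v:\tau\in\R\}$. Put $a(y):=\ip{v}{y-x}$ and $b(y):=f(y)-f(x)-\ip{s_0}{y-x}$. Then $s_0+\tau v\in\Pi(X)$ iff $\tau a(y)\le b(y)$ for all $y\in X$. The sign of $a$ splits $X$ into at most three lattice-convex sets. By Lemmas~\ref{lem:order} and~\ref{lem:search}, we can minimize $b/|a|$ where $a>0$, minimize $b/|a|$ where $a<0$, and minimize $b$ where $a=0$, with $O(L)$ queries. On $V$, the constraints of these minimizers imply all the others. So now $\Pi(Q)\cap V=\Pi(X)\cap V$, and we are done.

Let $j\ge2$. We simulate $\Search(X,\prec_s)$ for all $s\in\Pi(Q)\cap V$ together, and stop if this set becomes empty. When the search queries a point, we query it. When it compares $y$ and $y'$, the outcome is determined by the sign of the known affine function
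\[
\phi(s):=f(y)-f(y')-\ip{s}{y-y'} .
\]
If $\phi$ is constant on $V$, the outcome is the same for all $s\in V$. Otherwise we apply the induction hypothesis to $V':=\{s\in V:\phi(s)=0\}$, which has dimension $j-1$. If this finds a point of $\Pi(X)$, we are done. If not, the convex set $\Pi(Q)\cap V$ now avoids $V'$, and so $\phi$ has the same sign on all of it. Thus the simulation can always continue.

Suppose that the simulation ends with output $w\in Q$, and take any $s\in\Pi(Q)\cap V$. The simulated run is the true run of $\Search(X,\prec_s)$, so $w$ minimizes $f-\ip{s}{\cdot}$ on $X$. Since $s\in\Pi(Q)$, we have $f(w)-\ip{s}{w}\ge f(x)-\ip{s}{x}$. Hence $s\in\Pi(X)$. We made $O(L)$ queries directly, and $O(L)$ recursive calls with $O(L^{j-1})$ queries each.
\end{proof}

Let $\Support(x)$ be the procedure that finds a slope $s_x$ as in Theorem~\ref{thm:support}, and then runs $\Search(X,\prec_{s_x})$ once more. It makes $O(L^d)$ queries.

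\section{Testing Convexity}

We now let $f:X\to\R$ be arbitrary, and prove our main result.

\begin{theorem}\label{thm:main}
For every fixed $d$, every lattice-convex $X\subseteq\Z^d$ and every $\epsilon\in(0,1)$, convexity on $X$ has a tester with one-sided error that makes $O(L^d/\epsilon)$ queries.
\end{theorem}

So far $\Support$ is defined only for convex functions. On an arbitrary function, it halts as soon as the values that it has read are not extendible. Up to its last query, such a run coincides with a run on some convex function. So the bound on the number of queries remains valid.

The check at a point $x$, written $\Chk(x)$, queries $x$, runs $\Support(x)$, and runs a procedure $\Explore(X,x)$ that is defined below. The last procedure uses a collection $\zeta$ of random choices, which is shared by all the checks. Given $\zeta$, the checks are deterministic. We call $x$ \emph{bad} if the values read by $\Chk(x)$ are not extendible, and \emph{good} otherwise. The theorem rests on two lemmas.

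\begin{lemma}\label{lem:cost}
For every $f$, the expected number of queries made by $\Chk(x)$, over $\zeta$ and a uniformly random $x\in X$, is $O(L^d)$.
\end{lemma}

\begin{lemma}\label{lem:good}
For every $f$ and every $\zeta$, the restriction of $f$ to the good points is extendible.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} (assuming Lemmas~\ref{lem:cost} and~\ref{lem:good})]
Let $CL^d$ be the bound in Lemma~\ref{lem:cost}, and let $h:=\lceil3/\epsilon\rceil$. The tester does the following.
\begin{itemize}
\item Choose $\zeta$, and choose $h$ independent uniformly random points of $X$.
\item Run $\Chk$ at each of these points, but stop rather than exceed $10hCL^d$ queries in total.
\item Reject iff the values read are not extendible.
\end{itemize}
A convex function is never rejected. Suppose that $f$ is $\epsilon$-far from convex. By Lemma~\ref{lem:good}, some convex function agrees with $f$ at all good points. So for every $\zeta$ there are at least $\epsilon N$ bad points, and the tester misses all of them with probability at most $(1-\epsilon)^h\le e^{-3}$. By Lemma~\ref{lem:cost} and Markov's inequality, it stops early with probability at most $1/10$. If neither event occurs, it rejects. Hence it rejects with probability at least $1-e^{-3}-1/10>2/3$.
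\end{proof}

\paragraph*{The list of a point.}
Let $Y\subseteq X$ be lattice-convex of dimension $k\ge1$. We say that an ellipsoid $A$ \emph{fits} $f$ in $Y$ if there is an affine function $\ell$ with
\[
A\subseteq\conv\{y\in Y:f(y)\le\ell(y)\}\subseteq\kappa A .
\]
If $f$ is convex, then by Lemmas~\ref{lem:order}(ii) and~\ref{lem:descend}, every ellipsoid in $\Descend(Y,\prec_s,\delta_1)$ fits $f$ in $Y$, whatever the slope $s$.

The next lemma is the main step. The symmetric sets in its proof are discrete analogues of Macbeath regions~\cite{Macbeath}, which play a similar role in the economic cap covering of B\'ar\'any and Larman~\cite{BL}.

\begin{lemma}\label{lem:list}
There is a deterministic procedure $\List(Y,z)$ that, for every $f$ and every $z\in Y$, returns $O(L)$ standard ellipsoids. It makes $O(L)$ queries, and none if $k=1$. If $f$ is convex, the list contains every thick standard ellipsoid $A$ that fits $f$ in $Y$ and has $z\in\frac12A$.
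\end{lemma}
\begin{proof}
For $k=1$, return all thick standard intervals $A$ with $z\in A\subseteq\conv(Y)$. Their lengths lie between $1$ and $|Y|$. Those with length in $[2^i,2^{i+1}]$ are $O(1)$-close to one another, so by (E2) the list has size $O(L)$.

Let $k\ge2$. Define
\[
Y_z:=\{v\in\Z^k:z+v\in Y,\ z-v\in Y\},\qquad f_z(v):=f(z+v)+f(z-v).
\]
The set $Y_z$ is lattice-convex. If its dimension is less than $k$, return the empty list. Otherwise, run $\Descend$ on $Y_z$ with the order given by $f_z$ and with the parameter $\delta_0$. Each value of $f_z$ costs two queries. If the values of $f$ read in this run cease to be extendible, halt and return the empty list. Otherwise, let $B_0,\dots,B_m$ be the ellipsoids of the descent. Put
\[
t_0:=\kappa/\delta_0,\qquad t_1:=6t_0(4\kappa+2),
\]
and return all standard ellipsoids that are $t_1$-close to one of the translates $z+B_i$.

If $f$ is convex, then so is $f_z$, and the order is convex by Lemma~\ref{lem:order}(i). The bounds on the queries and on the size of the list then follow from Lemma~\ref{lem:descend} and (E2). They hold for every $f$ because of the halting rule.

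Now let $f$ be convex, let $A$ be as in the statement, and let $\ell$ be an affine function that shows that $A$ fits $f$. Consider
\[
M:=\{v\in Y_z:f_z(v)\le2\ell(z)\}.
\]
This set has two properties.
\begin{itemize}
\item It contains every $v\in\Z^k$ with $\|v\|_A\le1/2$. Indeed, both $z+v$ and $z-v$ then lie in $A$. So they lie in $Y$, and $f\le\ell$ at both by convexity.
\item Every $v\in M$ has $\|v\|_A\le\kappa+1/2$. Indeed, $2\ell(z)=\ell(z+v)+\ell(z-v)$. So $f\le\ell$ at one of the points $z\pm v$, and that point lies in $\kappa A$.
\end{itemize}
Let $D:=\{v\in\R^k:\|v\|_A\le1/4\}$. As $A$ is thick and $1/2-2\delta_1\ge1/4$, these properties and (E3) give
\begin{equation}\label{eq:M}
D\subseteq\conv(M)\subseteq(4\kappa+2)D .
\end{equation}
In particular $Y_z$ has dimension $k$, and the descent is carried out. Let $p_0,\dots,p_m$ be its pivots, and let $i$ be the largest index with $M\subseteq S(p_i)$. This exists since $S(p_0)=\conv(Y_z)$. By \eqref{eq:sandwich} and \eqref{eq:M},
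\[
D\subseteq\kappa B_i .
\]
Hence $\|\cdot\|_{B_i}\le4\kappa\|\cdot\|_A$ by (E1). Since $A$ is $\delta_1$-thick and $4\kappa\delta_1=\delta_0$, the ellipsoid $B_i$ is $\delta_0$-thick. Therefore $i<m$.

The set $M$ is an initial segment of the order on $Y_z$, and any two initial segments are nested. As $M\not\subseteq S(p_{i+1})$, we get
\[
B_{i+1}\subseteq S(p_{i+1})\subseteq\conv(M)\subseteq(4\kappa+2)D .
\]
By Lemma~\ref{lem:descend} and (E1), $B_i\subseteq t_0B_{i+1}\subseteq t_0(4\kappa+2)D$. So $B_i$ and $D$ are $t_0(4\kappa+2)$-close. Finally, $z+D$ and $A$ are $6$-close, because $z\in\frac12A$. Thus $A$ is $t_1$-close to $z+B_i$, and is on the list.
\end{proof}

\paragraph*{Exploring around a point.}
For every lattice-convex $Y\subseteq X$ of dimension $k\ge1$, and every thick standard ellipsoid $A\subseteq\conv(Y)$, choose a point $z_{Y,A}$ uniformly from $\frac12A\cap\Z^k$. This set is nonempty by (E4), and is contained in $Y$. The choices are independent, and together they form $\zeta$. The tester can draw each one when it is first needed.

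We say that $A$ is \emph{approved} in $Y$ if it appears in $\List(Y,z_{Y,A})$. Only finitely many ellipsoids are approved. The \emph{neighbours} of $A$ are the standard ellipsoids that are $(\kappa/\delta_1)$-close to it. By (E2) there are $O(1)$ of them.

For $y\in Y$, the procedure $\Explore(Y,y)$ does nothing if $Y=\{y\}$. Otherwise it \emph{visits} the rounding $A_0$ of $\conv(Y)$. A visit to a standard ellipsoid $A$ has no effect if $A$ was already visited in this call, if $A\not\subseteq\conv(Y)$, or if $y\notin\kappa A$. Any other visit proceeds as follows.
\begin{itemize}
\item If $A$ is thick, run $\List(Y,z_{Y,A})$ to learn whether $A$ is approved. If it is, query the points of $R_A\cap Y$, and visit all the neighbours of $A$.
\item If $A$ is not thick, call $\Explore(Y',y)$, where $Y'$ is the slice of $A$ that contains $y$.
\end{itemize}
No slope appears in this procedure. We first show that it is cheap on average, even when $f$ is not convex.

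\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Let $q(Y,y)$ be the number of queries made by $\Explore(Y,y)$. We prove by induction on the dimension $k$ of $Y$ that
\begin{equation}\label{eq:cost}
\E\sum_{y\in Y}q(Y,y)=O(|Y|\,L^k).
\end{equation}
The lemma follows by taking $Y=X$, since $\Support$ makes $O(L^d)$ queries.

For $k=0$ there are no queries. Let $k\ge1$. Let $\mathcal A$ be the set of ellipsoids approved in $Y$, and let $\mathcal V$ consist of $A_0$ and all neighbours of members of $\mathcal A$. These sets do not depend on $y$, and $\mathcal V$ contains every visited ellipsoid. By the choice of $z_{Y,A}$ and Lemma~\ref{lem:list},
\[
\E\sum_{A\in\mathcal A}\bigl|\tfrac12A\cap\Z^k\bigr|
\le\sum_{A}\bigl|\{z\in Y:A\in\List(Y,z)\}\bigr|
=\sum_{z\in Y}|\List(Y,z)|=O(|Y|L).
\]
If $A'$ is a neighbour of $A\in\mathcal A$, then $\kappa A'\subseteq(\kappa^2/\delta_1)A$ by (E1). So (E4) gives $|Y\cap\kappa A'|=O(|\frac12A\cap\Z^k|)$. Each $A$ has $O(1)$ neighbours, and $A_0$ contributes at most $|Y|$. Therefore
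\begin{equation}\label{eq:mass}
\E\sum_{A\in\mathcal V}|Y\cap\kappa A|=O(|Y|L).
\end{equation}

Now condition on the points $z_{Y,A}$ for this $Y$, which determine $\mathcal V$. An ellipsoid $A\in\mathcal V$ causes queries only for points $y\in Y\cap\kappa A$. If $A$ is thick, each such point pays $O(1)$ queries when $k=1$, and $O(L)$ queries when $k\ge2$. If $A$ is not thick, its slices partition $Y\cap\kappa A$. The calls on these slices use random choices that are independent of the conditioning. So by induction they make $O(|Y\cap\kappa A|\,L^{k-1})$ queries in total, in expectation.

In every case $A$ accounts for $O(|Y\cap\kappa A|\,L^{k-1})$ queries in expectation. Together with \eqref{eq:mass}, this proves \eqref{eq:cost}.
\end{proof}

It remains to show that the good points are consistent with one another. If a good point $y$ lay below the plane found by a good point $x$, then the search run by $x$ would be led to $y$.

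\begin{proof}[Proof of Lemma~\ref{lem:good}]
Let $x$ and $y$ be good. Some convex function agrees with $f$ on the points read by $\Chk(x)$. So $\Support(x)$ runs to completion exactly as it would on that function, and finds a slope $s:=s_x$. We show that
\begin{equation}\label{eq:goal}
f(y)-\ip{s}{y}\ \ge\ f(x)-\ip{s}{x}.
\end{equation}
Since $y$ is an arbitrary good point, Lemma~\ref{lem:ext} then completes the proof.

Suppose that \eqref{eq:goal} fails. Let $\prec_s$ be the order on $X$ given by $f-\ip{s}{\cdot}$, and let $\Sigma$ be the final run of $\Search(X,\prec_s)$ in $\Support(x)$. By Theorem~\ref{thm:support}, applied to the convex function above, every point $r$ queried in $\Sigma$ has $f(r)-\ip{s}{r}\ge f(x)-\ip{s}{x}$. Hence
\begin{equation}\label{eq:below}
y\prec_s r\quad\text{for every point $r$ queried in $\Sigma$.}
\end{equation}
Since $y$ is good, some convex function $g$ on $X$ agrees with $f$ on all points read by $\Chk(y)$, including $y$. Let $\prec^g$ be the convex order given by $g-\ip{s}{\cdot}$.

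Call a set $Y\ni y$ \emph{common} if $\Sigma$ calls $\Search(Y,\prec_s)$ and $\Chk(y)$ calls $\Explore(Y,y)$. The set $X$ is common. We show that if $Y$ is common and has positive dimension, then some set of smaller dimension is common. It follows that $\{y\}$ is common. So $\Sigma$ queries $y$, which contradicts \eqref{eq:below}.

Let $A_0,\dots,A_m$ and $p_0,\dots,p_m$ be the ellipsoids and pivots of $\Descend(Y,\prec^g,\delta_1)$. Every $A_i$ fits $g$ in $Y$, and in particular lies in $\conv(Y)$. We prove three statements by induction on $i$:
\begin{enumerate}[(a)]
\item $A_i$ is also the $i$th ellipsoid of the descent that $\Sigma$ performs in $Y$;
\item $y\in\kappa A_i$;
\item $\Explore(Y,y)$ visits $A_i$.
\end{enumerate}
They hold for $i=0$. Suppose that they hold for some $i<m$, so that $A_i$ is thick. By (b) and (c), $\Explore(Y,y)$ runs $\List(Y,z_{Y,A_i})$. This run reads only points where $f=g$, so it returns the same list as it would on $g$. By Lemma~\ref{lem:list} applied to $g$, the list contains $A_i$. Thus $A_i$ is approved, and $\Explore(Y,y)$ queries $R_{A_i}\cap Y$.

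Hence $f=g$ on $R_{A_i}\cap Y$, and the two descents sort this set in the same way. They choose the same pivot $p_{i+1}$ and the same ellipsoid $A_{i+1}$, which proves (a). The pivot is queried in $\Sigma$, so $y\prec_s p_{i+1}$ by \eqref{eq:below}. As $f$ and $g$ agree at both points, $y\prec^g p_{i+1}$. Lemma~\ref{lem:descend}, applied to $\prec^g$, now gives $y\in\kappa A_{i+1}$, which is (b). The same lemma shows that $A_{i+1}$ is a neighbour of the approved ellipsoid $A_i$, which gives (c).

Finally, $A_m$ is not thick, and $y$ lies in one of its slices $Y'$. By (a), $\Sigma$ calls $\Search(Y',\prec_s)$. By (b) and (c), $\Explore(Y,y)$ calls $\Explore(Y',y)$. So $Y'$ is common, as required.
\end{proof}

\vspace{0.1in}
\noindent\textbf{Conclusion.} Convexity on $[n]^d$ can be tested with polylogarithmically many queries for every fixed $d$. We do not know whether the exponent $d$ is needed. The $\Omega(\log n)$ lower bound for the line~\cite{BBB} carries over to $[n]^d$, by considering functions of the first coordinate alone. So for constant $\epsilon$, the complexity in the plane lies between $\log n$ and $\log^2 n$, up to constant factors. Our constants grow at least exponentially with $d$, and we leave open whether such growth is necessary for adaptive testers.

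\appendix
\section{Convex Orders and Ellipsoids}

\subsection*{Proof of Lemma~\ref{lem:order}}

(i) Suppose that $y=\sum_i\lambda_iy_i$ is a convex combination with all $\lambda_i>0$ and all $y_i\prec y$. Let $\tau:=b(y)/a(y)$. The convex function $b-\tau a$ is zero at $y$ and at most zero at every $y_i$. So it is zero at every $y_i$. Then every $y_i$ is tied with $y$, and is lexicographically smaller than $y$. The same is true of any convex combination of the $y_i$, a contradiction.

(ii) Since $X$ is finite, some linear function $\lambda$ orders it lexicographically. For small enough $\eta>0$, the function $h:=f-\ip{s}{\cdot}+\eta\lambda$ is injective on $X$ and gives the order $\prec_s$. The initial segment that ends at $p$ is $\{y\in X:h(y)\le h(p)\}$, which has the required form. \qed

\subsection*{Proof of Lemma~\ref{lem:ell}}

We use two published results. \emph{John's theorem}~\cite{John} states that every convex body $P\subseteq\R^k$ contains an ellipsoid $J$ with $P\subseteq kJ$. \emph{Khinchine's flatness theorem} (see~\cite{KL}) states that there is a constant $w_k$ with the following property. If a convex body in $\R^k$ contains no point of $\Z^k$, then for some nonzero $a\in\Z^k$, the function $\ip{a}{\cdot}$ varies by at most $w_k$ on the body.

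\medskip\noindent
(E1) Let $\|v\|_A\le1$. Both $c_A+v$ and $c_A-v$ lie in $tB$, so $\|v\|_B\le t$. For $r\ge1$,
\[
\|c_A+rv-c_B\|_B\le\|c_A+v-c_B\|_B+(r-1)\|v\|_B\le rt .
\]
The statement on closeness follows by applying this inclusion in both directions.

\medskip\noindent
(E2) Take a maximal family of ellipsoids in which no two distinct members are $2$-close. By maximality, every ellipsoid is $2$-close to a member. Given $P$, take $J$ from John's theorem and a member $A$ that is $2$-close to $\frac12J$. Then $A\subseteq J$ and $\frac12J\subseteq2A$. By (E1), $P\subseteq dJ\subseteq4dA$.

An ellipsoid that is $t$-close to the unit ball $U$ has the form $c+TU$, where $|c|\le t$ and $T$ is symmetric with eigenvalues in $[1/t,t]$. These parameters range over a compact set. So such ellipsoids fall into finitely many classes, within each of which any two are $2$-close. Closeness is invariant under affine bijections, so the same number of classes suffices around any ellipsoid. Each class contains at most one member of the family.

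\medskip\noindent
(E3) Take coordinates in which $\|\cdot\|_A$ is the Euclidean norm and $D$ is centred at the origin. For a unit vector $u$, the ball of radius $r$ around $(r'-r)u$ lies in $D$. So it contains a point $x\in R$, and $\ip{u}{x}\ge r'-2r$. Thus the support function of $\conv(R\cap D)$ is at least $r'-2r$ in every unit direction.

\medskip\noindent
(E4) Consider the Voronoi cells of $\Z^k$ in the norm $\|\cdot\|_A$. They tile $\R^k$ and have volume $1$. Each lies in the $A$-ball of radius $\delta\le1/4$ around its lattice point, so $\vol A\ge1$. The cells of the lattice points in $\frac12A$ cover $\frac14A$, and the cells of the lattice points in $tA$ lie in $(t+1)A$. This gives the other two inequalities.

For the net, take a maximal subset of $\kappa A$ whose points are at pairwise $\|\cdot\|_A$-distance more than $\delta$. It has at most $(1+2\kappa/\delta)^k$ points. Move each of them to a lattice point within distance $\delta$, and let $R_A$ consist of the resulting points that lie in $\kappa A$. An $A$-ball of radius $2\delta$ inside $\kappa A$ has its centre within distance $2\delta$ of one of the moved points. That point lies in the ball, and hence in $R_A$.

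\medskip\noindent
(E5) Some $A$-ball of radius $\delta$ contains no lattice point. Let $a$ be the vector given for this ball by the flatness theorem. Then $\ip{a}{\cdot}$ varies by at most $w_k\kappa/\delta$ on $\kappa A$. It is an integer at lattice points, so it takes $O(1)$ values on $\kappa A\cap\Z^k$. \qed

\end{document}
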